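\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\EE{\mathcal E}
\def\LL{\mathcal L}
\def\TT{\mathcal T}
\def\QQ{\mathbf Q}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\md{\operatorname{mod}}

\begin{document}

\title[Global H\"older continuity of the physical measure]
{Global Whitney--H\"older continuity of the physical measure in the quadratic family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the physical measure $\mu_c$ of $f_c(x)=x^2+c$ as a function of $c$ on the whole interval $[-2,1/4]$, including the periodic windows of all orders.

{\it Whitney bounds:} There are $\kappa>0$ and $C\ge1$ such that, for every small $\epsilon$, the map $c\mapsto\mu_c$ is $\kappa$-H\"older with constant $\epsilon^{-C}$ outside a set of measure $\epsilon$. This holds in the Wasserstein distance $d_W$, and in $L^1$ for the invariant densities.

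{\it Mean bounds:} With no parameter excluded,
$$\int d_W(\mu_c,\mu_{c+h})\,dc\le C|h|^\kappa .$$
The response function of every Lipschitz observable thus lies in a Sobolev space of positive order. The proof also shows that the parameters which are neither regular nor stochastic have Hausdorff dimension less than one.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

An invariant probability measure is called physical if it describes the time averages of a set of initial conditions of positive Lebesgue measure. Response theory asks how this measure moves when the dynamics is perturbed. For uniformly hyperbolic attractors it moves differentiably \cite{Ru}. When bifurcations are dense, the basic test case is the quadratic family $f_c(x)=x^2+c$; see the survey \cite{Ba}.

A quadratic map is {\it regular} if it has an attracting cycle, and {\it stochastic} if it has an absolutely continuous invariant probability measure. In both cases it has a unique physical measure $\mu_c$ \cite{MS}. Regular parameters are open and dense \cite{GS,L1}, stochastic ones have positive measure \cite{Ja}, and by a theorem of Lyubich the two classes together have full measure \cite{L2,MN,L3}. The resulting function $c\mapsto\mu_c$ is very irregular. Some maps have no physical measure \cite{HK}, and continuity fails even at good Collet--Eckmann parameters \cite{Th}.

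Positive results have therefore been sought on selected sets of parameters. Continuity on such sets was proved in \cite{RS,Ts,Fr}. Baladi, Benedicks and Schnellmann \cite{BBS} showed that almost every Collet--Eckmann parameter $c_0$ is a density point of a set on which
$$\Big|\int A\,d\mu_c-\int A\,d\mu_{c_0}\Big|\le C(c_0)\|A\|_{C^{1/2}}\,|c-c_0|^{1/2}\big|\log|c-c_0|\big|^{5}.$$
Their theorem says neither how many parameters are discarded nor how large $C(c_0)$ is. It also makes no comparison with the regular parameters, which are dense. So it does not bound the effect of a perturbation of given size on a randomly chosen map. The same obstacle appears in the programme of fractional response \cite{BS}, since a fractional derivative at one parameter involves all the others.

We obtain a H\"older bound on the entire parameter interval. Theorem~\ref{t1} says that the H\"older constant is polynomial in the inverse of the discarded measure. Theorem~\ref{t2}, which follows from it, discards nothing. We know of no earlier modulus of continuity of either kind. Our exponent is uniform but not explicit, and we do not recover the local exponent $1/2$ of \cite{BBS}.

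Let us describe the difficulties. Parameter exclusion gives up a fixed proportion of the parameters, and the estimates of \cite{AM} start at a scale which depends on the parameter in an uncontrolled way. Here all combinatorics must be treated, including long central cascades and many renormalisations. We attach to each parameter a {\it complexity} $\QQ(c)$ and prove three statements.

First, {\it a positive power of $\QQ$ is integrable}. This comes from a supermartingale on the tree of parapuzzle pieces. Cascades are controlled by applying Harnack's inequality to two holomorphic functions which vanish at the ends of a window. The estimates survive quasisymmetric changes of parameter, so they can be multiplied over successive renormalisations. Second, {\it the geometry of $f_c$ degenerates at most polynomially in $\QQ(c)$}. Third, {\it this geometry controls the invariant density}. We use no tower, spectral gap or Collet--Eckmann condition. Instead we show that two almost invariant densities with some regularity cannot be mutually singular.

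Our main inputs are Lyubich's theorems on the principal nest, the parapuzzle and the renormalisation horseshoe \cite{L1,L2,L3}. We borrow from Avila and Moreira \cite{AM} the idea that scaling factors typically decay very fast, and the idea of making estimates quasisymmetrically robust. Lemma~\ref{l.mass} adapts an argument of \cite{BSS,BRSS}.

The paper is organised as follows. The rest of this section contains the statements. Section~\ref{s.prel} collects the tools. In Section~\ref{s.main} we define $\QQ$, state three propositions, and deduce the theorems. The propositions are proved in Sections~\ref{s.par}, \ref{s.geo} and~\ref{s.dens}. One derivative estimate is left to Appendix~\ref{s.app}.

\subsection{Setting}
Let $\EE=[-2,1/4]$. For $c\in\EE$, let $\alpha\le\beta$ be the fixed points of $f=f_c$, and put $X=X_c=[-\beta,\beta]\subset[-2,2]$. If $c$ is stochastic, write $\mu_c=\phi_c\,dx$. Otherwise put $\phi_c=0$. We write $|E|$ for Lebesgue measure, $B_r=(-r,r)$, and
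$$d_W(\mu,\mu')=\sup_{\operatorname{Lip}(A)\le1}\Big|\int A\,d\mu-\int A\,d\mu'\Big|,\qquad
[u]_\kappa=\sup_{h\ne0}\frac{\|u(\cdot+h)-u\|_{L^1(\R)}}{|h|^\kappa}.$$
The letters $C\ge1$, $a>0$ and $\theta\in(0,1)$ denote absolute constants, which may change from line to line.

\subsection{H\"older regularity on the whole parameter interval}

\begin{theorem}[Global Whitney--H\"older continuity]\label{t1}
There are $\kappa>0$ and $C\ge1$ with the following property. For every $0<\epsilon\le1/2$ there is a Borel set $\Lambda_\epsilon\subset\EE$ of regular or stochastic parameters, with $|\EE\setminus\Lambda_\epsilon|\le\epsilon$, such that for all $c,c'\in\Lambda_\epsilon$
$$d_W(\mu_c,\mu_{c'})+\|\phi_c-\phi_{c'}\|_{L^1}\le\epsilon^{-C}|c-c'|^\kappa,\qquad[\phi_c]_\kappa\le\epsilon^{-C}.$$
\end{theorem}

\begin{theorem}[H\"older continuity in the mean]\label{t2}
There are $\kappa>0$ and $C\ge1$ such that for all $h$
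$$\int_{\EE\cap(\EE-h)}\Big(d_W(\mu_c,\mu_{c+h})+\|\phi_c-\phi_{c+h}\|_{L^1}\Big)\,dc\le C|h|^\kappa .$$
For $0<\kappa'<\kappa$ and Lipschitz $A$, the function $c\mapsto\int A\,d\mu_c$ belongs to $W^{\kappa',1}(\EE)$, and $(c,x)\mapsto\phi_c(x)$ belongs to $W^{\kappa',1}(\EE\times\R)$.
\end{theorem}

Finding the best exponent in Theorem~\ref{t2} is a natural problem. The integral dominates the measure of the set where exactly one of $c$ and $c+h$ is stochastic. Numerical studies of that quantity \cite{Fa,GMOY,HO} suggest an exponent smaller than $1/2$.

\subsection{The exceptional parameters}
The same estimates sharpen the regular or stochastic dichotomy.

\begin{theorem}\label{t3}
The set of $c\in\EE$ which are neither regular nor stochastic has Hausdorff dimension less than one.
\end{theorem}

We recall that Avila and Moreira announced a bound of this kind, at least for the infinitely renormalisable parameters. We have not seen a text, and claim no priority for Theorem~\ref{t3}.

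\section{Preliminaries -- Tame maps -- Parapuzzle}\label{s.prel}

\subsection{Distortion and expansion}
For intervals $E\subset T=(u,v)$, let $\ell=\ell_T(E)$ be the length of $E$ in the hyperbolic metric $|T|\,dx/((x-u)(v-x))$. Then
\begin{equation}\label{e.hyp}
|E|\le\ell\,|T|,\qquad e^{\ell/2}-1\le\frac{|E|}{\dist(E,\partial T)}\le e^\ell-1,
\end{equation}
and the inclusion $E\to T$ contracts hyperbolic metrics by the factor $\tanh(\ell/4)$. Since $f$ has negative Schwarzian derivative, its diffeomorphic iterates do not decrease hyperbolic length, and the moduli of their derivatives have no interior local minimum \cite{MS}. An inverse branch of $f^n$ defined on $T$ extends univalently to $\C\setminus(\R\setminus T)$, so Koebe's theorem applies to it.

Suppose that an interval $\hat E$ lies to the left of $f(p)$, where $p>0$, and that $|\hat E|\le\xi\dist(\hat E,f(p))$. Then each component $E$ of $f^{-1}(\hat E)$ satisfies
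\begin{equation}\label{e.sqrt}
|E|\le6\max(\xi,\sqrt\xi)\,\dist(E,\partial B_p).
\end{equation}
Indeed, if $[x,y]$ is the nonnegative half of the preimage, then $y^2-x^2\le\xi(p^2-y^2)$, and one distinguishes the cases $y\ge p/2$ and $y<p/2$.

For $x\in X$, let $T\subset\R$ be the maximal interval around $x$ on which $f^n$ is monotone. Put
$$r_n(x)=\dist(f^n(x),\partial f^n(T)),\qquad\varrho(r)=\inf_{j\ge0}|f^j([0,r])|\quad(0<r\le1).$$
A finite endpoint of $T$ is mapped to $0$ by some $f^i$ with $i<n$. Hence
\begin{equation}\label{e.lap}
r_n(x)=\big|f^{n-i}\big([0,|f^i(x)|]\big)\big|\quad\text{for some }0\le i<n.
\end{equation}

\begin{lemma}\label{l.exp}
For $x\in X$ and $n\ge1$,
\begin{equation}\label{e.neh}
|Df^n(x)|^2\ge\frac{r_n(x)^2}{16}\sum_{j<n}|Df^j(x)|^2 .
\end{equation}
Suppose that $x,\dots,f^{n-1}(x)\notin B_r$, and write $\varrho=\varrho(r)$. Then $r_n(x)\ge\varrho$, and for every interval $S\ni x$,
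$$|Df^n(x)|\ge C^{-1}\varrho\,e^{n\varrho^2/C},\qquad|f^n(S)|\ge C^{-1}\min\big(\varrho,|Df^n(x)||S|\big).$$
\end{lemma}

\begin{proof}
The Schwarzian derivative of $f$ is at most $-3/8$ on $X$. So that of $f^n$ at $x$ is at most $-\frac38\sum_{j<n}|Df^j(x)|^2$. The inverse branch is univalent on the disc of radius $r_n(x)$ around $f^n(x)$. By the Kraus--Nehari inequality \cite{Ne}, its Schwarzian at the centre has modulus at most $6/r_n(x)^2$. This gives \eqref{e.neh}.

If the orbit avoids $B_r$, then $r_j(x)\ge\varrho$ for $j\le n$ by \eqref{e.lap}. The sum in \eqref{e.neh} then grows by a factor at least $1+\varrho^2/16$ at each step. The last claim follows from Koebe's theorem.
\end{proof}

\subsection{Nice intervals -- Tame maps}
An interval $I=B_q$ is {\it nice} if the orbit of $\partial I$ avoids $I$. The following facts are standard. Pullbacks of $I$ are nested or disjoint. Each branch of the first landing map to $I$ is a diffeomorphism onto $I$. So is each branch of the first return map, except on the {\it central} domain $I'=B_{q'}$. The orbit of $f(q')$ avoids $I$, and the landing branches to $I'$ extend diffeomorphically onto $I$.

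By the last two facts, \eqref{e.hyp} and \eqref{e.sqrt}, every return domain $T$ of $I'$ satisfies
\begin{equation}\label{e.ret}
|T|\le6\max(\xi,\sqrt\xi)\dist(T,\partial I'),\qquad\xi=\frac{4qq'}{(q-q')^2}.
\end{equation}

The next definition involves three absolute constants. We fix $\epsilon_0$ in Lemma~\ref{l.mass}, independently of the other two. Then $\theta_1<1$ and $C_1$ are fixed in Section~\ref{s.geo}.

\begin{definition}[Tame maps]
Let $K\ge2$. The map $f$ is {\it $K$-tame} if $0$ is not periodic and there are nice intervals $I_k=B_{b_k}$, $k\ge0$, each the central return domain of the preceding one, such that:
\begin{itemize}
\item[(T1)] $1/K\le b_0\le1$, and $|T|\le K\dist(T,\partial I_0)$ for each return domain $T$ of $I_0$;
\item[(T2)] $b_{k+1}/b_k\le\min(\epsilon_0,\theta_1^k)$ for all $k\ge0$;
\item[(T3)] $\varrho(r)\ge(r/K)^{C_1}$ for $0<r\le1$.
\end{itemize}
\end{definition}

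\subsection{The principal nest and its tiles}
Let $c_*=-1.543\ldots$ be the parameter at which $f^2(0)=-\alpha$. For $c\in[-2,c_*)$, consider the Yoccoz puzzle defined by the two rays landing at $\alpha$. Let $V^{-1}$ and $V^0$ be the critical pieces of depths $1$ and $3$. For $n\ge0$, let $V^{n+1}$ be the central domain of the first return map to $V^n$, if $0$ returns.

The real traces $I^n=V^n\cap\R=B_{q_n}$ are nice. We have $I^{-1}=(\alpha,-\alpha)$ and $I^0=\{x\in I^{-1}:f^2(x)>-\alpha\}$. The map $f^2$ sends both components of $I^{-1}\setminus\overline{I^0}$ diffeomorphically onto $I^{-1}$. Hence the two facts behind \eqref{e.ret} hold for the pair $I^0\subset I^{-1}$ too.

We group the nest into {\it levels}. Put $n_{-1}=-1$ and $n_0=0$. At level $l\ge0$, write $n=n_l$ and
$$U=V^n,\qquad V=V^{n+1},\qquad\check U=V^{n_{l-1}},\qquad I=U\cap\R=B_q,\qquad\check I=\check U\cap\R=B_{\check q}.$$
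Let $g$ be the first return map to $U$. If $g(0)\in V^{n+N-1}\setminus V^{n+N}$, put $n_{l+1}=n+N$. Then $g$ maps $V^{n+k}$ onto $V^{n+k-1}$ with degree two for $1\le k\le N$. The level is {\it central} if $g(0)\in V$.

We use the correspondence between puzzle and parapuzzle in the following form \cite[\S3]{L2}, \cite[\S3]{ALS}.

\smallskip
\noindent{\bf(P1)} {\it To a piece $P$ of depth $m\ge2$ containing the critical value corresponds a Jordan disc $\Delta(P)$ of parameters, symmetric about $\R$. Over it, the boundaries of the pieces of depth at most $m+1$ move holomorphically, preserving the B\"ottcher coordinate. If a piece $P'\subset P$ containing the critical value moves over $\Delta(P)$, then $\Delta(P')=\{c\in\Delta(P):c\in P'_c\}$. If $f^{p-1}$ maps $P$ univalently onto a piece $Y$, then $\varphi(c)=f_c^p(0)$ is a {\rm diagonal} for $Y$. This means that $\varphi(c)\in Y_c$ on $\Delta(P)$, and that $\varphi(c)$ runs once around $\partial Y_c$ as $c$ runs around $\partial\Delta(P)$.}
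\smallskip

The disc $\Delta=\Delta(f(V))$, or its real trace $J$, is a {\it tile} of level $l$. Distinct tiles of one level are disjoint. Over $\Delta$, the piece $U$ and all its return domains move holomorphically, and $g_c(0)$ is a diagonal for $U$. Its unique zero is the {\it centre} of the tile. Put
$$\Delta^{\rm cen}=\{c\in\Delta:g_c(0)\in V_c\},\qquad\Pi(J)=\Delta^{\rm cen}\cap\R .$$
The tiles of level $l+1$ inside $J$ are its {\it children}. A child is {\it central} if it lies in the interval $\Pi(J)$. The {\it rank} of a noncentral child is the least $k\ge1$ with $g^{k+1}(0)\in V$.

All of $[-2,c_*)$ lies in one Misiurewicz wake. So \cite[Theorem III]{L1} and \cite[Theorem A]{L2} give the following.

\smallskip
\noindent{\bf(P2)} {\it For each tile of level $l$ we have $\md(U_c\setminus\overline{V_c})\ge(l+1)/C$ for all $c\in J$, and $\md(\Delta\setminus\overline{\Delta'})\ge1/C$ for every child $\Delta'$.}
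\smallskip

In particular $q/\check q\le\theta$ (at level $0$ by compactness), and
\begin{equation}\label{e.lam}
\lambda(J):=\sup_{c\in J}\frac{q_{n+1}}{q_n}\le\theta^{l+1}.
\end{equation}
Constant factors can thus be absorbed in powers of $\lambda(J)$.

Straightening maps the connectedness locus of the family $g_c:V_c\to U_c$ homeomorphically onto the Mandelbrot set \cite{DH}. The real trace of this locus is an interval $W(J)\subset\Pi(J)$. Its {\it root} and its {\it tip} correspond to $1/4$ and $-2$.

Every $c\in[-2,c_*)$ lies in some $W(J)$, or lies in tiles of all levels, or is a Misiurewicz parameter ($0$ is not recurrent and all cycles repel). Misiurewicz parameters are stochastic \cite{Mi} and have measure zero \cite{Sa}.

\subsection{Renormalisation}
The {\it windows of order one} are the intervals $W(J)$ and the doubling window $[c_*,-3/4)$. On each of them, renormalisation followed by straightening defines a homeomorphism $\sigma$ onto $\EE$ (minus $1/4$ in the doubling case). The {\it windows of order $j$} are the domains of the branches of $\sigma^j$, and $\EE$ has order zero. For a window $W$ of order $j$, put
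$$W^*=W\cap\sigma^{-j}[-2,0],\qquad H(W)=W\cap\sigma^{-j}(-3/4,1/4).$$
The intervals $H(W)$ are the components of the set of regular parameters.

\smallskip
\noindent{\bf(R1)} \cite[Theorem 1.5 of the arXiv version]{L3} {\it The maps $\sigma^j:W^*\to[-2,0]$ are quasisymmetric, uniformly in $j$ and $W$.}
\smallskip

Let $\nu_W$ be the image under $\sigma^j$ of normalised Lebesgue measure on $W^*$. By (R1), for intervals $E\subset E'\subset[-2,0]$,
\begin{equation}\label{e.nu}
C^{-1}(|E|/|E'|)^C\le\nu_W(E)/\nu_W(E')\le C(|E|/|E'|)^a .
\end{equation}

\noindent{\bf(R2)} (Complex bounds \cite{LS,LY}; see also \cite[\S2]{L3}.) {\it For $c\in W^*$, the $j$th renormalisation $F=f_c^p$ has a quadratic-like restriction of modulus at least $1/C$.}
\smallskip

Let $R^j\ni0$ be the open restrictive interval of $F$, with $R^0=(-\beta,\beta)$. By (R2), the maps $f^i$, $i<p$, have bounded distortion on $f(R^j)$. Moreover $F|R^j$ is conjugate to $f_{\sigma^jc}$ by a uniformly quasisymmetric map. This conjugacy transports the nest of $\sigma^jc$ to a nest of nice intervals of $f_c$, for which we keep the same notation. Ratios of lengths of nested intervals change at most by a bounded power and a bounded factor. Ratios bounded away from $1$ remain so.

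\begin{lemma}\label{l.real}
Consider a level of a nest, transported or not, and put $\eta=\min(1,q_{n-1}/q_n-1)$. The landing branches to $I$ extend diffeomorphically onto $\check I$, and so have bounded distortion. The landing domain $L$ which contains the critical value satisfies $|L|\le C(q/\check q)\dist(L,f(q))$. On the domain of $g$,
\begin{equation}\label{e.Dg}
|Dg(x)|\ge C^{-1}\eta\,\frac{|x|}{q-|x|}.
\end{equation}
\end{lemma}

\begin{proof}
At level $0$ the extension was noted above. At other levels, let $m=n_{l-1}$ and consider an orbit landing in $I$. The central branch of $\check I$ maps $I^{k}\setminus I^{k+1}$ into $I^{k-1}\setminus I^k$ for $m<k<n$. So the last visit to $\check I\setminus I$, if there is one, is to a noncentral return domain of $\check I$. Going backwards, the pullback of $\check I$ at each earlier visit lies in one of the sets $I^k\setminus I^{k+1}$, $m\le k<n$. Hence no pullback contains $0$.

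The orbit of $q$ reaches $\partial\check I$ before $0$ returns to $I$. So the extension of $L$ omits $f(q)$, and \eqref{e.hyp} bounds $|L|$.

Finally, write $g=f^s\circ f$ near $x$. The extension of $f^s$ over $(1+\eta/C)I\subset I^{n-1}$ has bounded distortion, and its domain omits $f(q)$. Thus $|Df^s(f(x))|(q^2-x^2)\ge\eta q/C$, which is \eqref{e.Dg}.
\end{proof}

The same argument shows that the complex landing branches to $U$ extend univalently onto $\check U$.

\section{The complexity of a parameter --- Proof of Theorems \ref{t1}--\ref{t3}}\label{s.main}

For a tile $J$ and $c\in J$, let $d_J(c)=\dist(c,\partial W(J))/|J|$. Put $d(J')=\inf_{J'}d_J$ if $J'$ is a central child of $J$, and $d(J')=1$ for all other tiles. If $J_0\supset\dots\supset J_l=J$ are the tiles containing $J$, set
$$Q(J)=\prod_{k=0}^l\frac1{\lambda(J_k)\,d(J_k)}.$$
Call $c<c_*$ {\it simple} if it lies in tiles of all levels and in only finitely many $\Pi(J)$. Define
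$$Q(c)=\begin{cases}
2&\text{if }c\ge c_*,\\
Q(J)&\text{if }c\in W(J),\\
Q(J)/d_J(c)&\text{if $c$ is simple and $J$ is the last tile with }c\in\Pi(J),\\
2/(c_*-c)&\text{if $c$ is simple and lies in no }\Pi(J),\\
\infty&\text{otherwise.}
\end{cases}$$
If $c$ is exactly $j$ times renormalisable, its {\it complexity} is $\QQ(c)=\prod_{i=0}^{j}Q(\sigma^ic)$. If $c$ is infinitely renormalisable, put $\QQ(c)=\infty$. For a window $W$ of order $j$, the number $\QQ(W)=\prod_{i<j}Q(\sigma^ic)$ does not depend on $c\in W$. On $H(W)$ we have $\QQ(c)=2\QQ(W)$.

\begin{proposition}[Moments of the complexity]\label{p.mom}
There is $\tau>0$ such that
$$\int_\EE\QQ(c)^\tau dc<\infty,\qquad\sum_W|W|\,\QQ(W)^\tau<\infty,\qquad\sup_W\sum_J\nu_W(\Pi(J))\,Q(J)^\tau<\infty .$$
Here $W$ runs over the windows of all orders and $J$ over the tiles of all levels.
\end{proposition}

\begin{proposition}[Complexity controls geometry]\label{p.geo}
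{\rm(a)} If $\QQ(c)<\infty$ and all cycles of $f_c$ repel, then $f_c$ is $\QQ(c)^C$-tame.

{\rm(b)} If $c\in H=H(W)$, then $|H|\ge\QQ(c)^{-C}$, and each point $x(c)$ of the attracting cycle satisfies $|x'(c)|\le(\QQ(c)/\dist(c,\partial H))^C$.
\end{proposition}

\begin{proposition}[Densities of tame maps]\label{p.dens}
Tame maps are stochastic. There is $\kappa>0$ such that, if $f_c$ and $f_{c'}$ are $K$-tame, then
$$[\phi_c]_\kappa\le K^C,\qquad\|\phi_c-\phi_{c'}\|_{L^1}\le K^C|c-c'|^\kappa .$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t1}]
By Proposition~\ref{p.geo}(b), $|W|\ge(2\QQ(W))^{-C}$. So Proposition~\ref{p.mom} gives $s<1$ with
\begin{equation}\label{e.sum}
\sum_W|W|^s<\infty .
\end{equation}
Let $\Lambda$ be the set of $c$ with $\QQ(c)\le K$, from which we remove, for each $W$, the points of $\overline{H(W)}$ at distance less than $1/K$ from $\partial H(W)$. Then
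$$|\EE\setminus\Lambda|\le CK^{-\tau}+\sum_W\min(|W|,2/K)\le CK^{-\tau}+CK^{s-1},$$
and this is at most $\epsilon$ for a suitable $K=\epsilon^{-C}$.

Each point of $\Lambda$ is regular or $K^C$-tame. If $c,c'\in\Lambda$ are both tame, apply Proposition~\ref{p.dens}. If $|c-c'|\ge1/K$, the H\"older bound is trivial. In the remaining case $c$ and $c'$ lie in the same $H(W)$, and Proposition~\ref{p.geo}(b) gives $d_W(\mu_c,\mu_{c'})\le K^C|c-c'|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
The integrand is bounded. By Theorem~\ref{t1}, the integral is at most $C\epsilon+C\epsilon^{-C}|h|^\kappa$. The same bound holds for $\int\|\phi_c(\cdot+h)-\phi_c\|_{L^1}dc$. Take $\epsilon$ to be a small power of $|h|$, and decrease $\kappa$. The Sobolev statements follow by integrating these bounds against $|h|^{-1-\kappa'}dh$ near $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Let $c$ be neither regular nor stochastic. Then it is neither tame nor Misiurewicz. So either $c$ is one of the countably many parabolic parameters, or $c$ lies in infinitely many windows, or $c\in W^*$ for some window of order $j$ and $\sigma^jc$ lies in infinitely many $\Pi(J)$.

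The second set has dimension at most $s$, by \eqref{e.sum}. For the third, \eqref{e.nu} and Proposition~\ref{p.geo}(b) give
$$\nu_W(\Pi(J))\ge C^{-1}|W(J)|^C\ge Q(J)^{-C}.$$
By Proposition~\ref{p.mom}, $\sum_J\nu_W(\Pi(J))^{s'}<\infty$ for some $s'<1$ independent of $W$. The interval $W\cap\sigma^{-j}\Pi(J)$ has length $|W^*|\nu_W(\Pi(J))$. So the third set is a countable union of sets of dimension at most $s'$.
\end{proof}

\section{Parameter estimates --- Proof of Proposition \ref{p.mom}}\label{s.par}

\subsection{From phase to parameter}
We say that a set is {\it well inside} a disc if its hyperbolic diameter there is at most $C$. Holomorphic motions are extended to $\C$ by S\l odkowski's theorem \cite{Sl}. The logarithm of the dilatation of such a motion $h_c$ is at most the hyperbolic distance from $c$ to the base point.

Let $\varphi$ be a diagonal for $Y$ over $\Omega$. Call a motion over $\Omega$ {\it admissible} if it extends the motion of $\partial Y$, and if its restriction to a neighbourhood of $\partial Y$ in $\overline Y$ extends over a neighbourhood of $\overline\Omega$. The {\it holonomy} $\chi(c)=h_c^{-1}(\varphi(c))$ is then proper and of degree one. It is a homeomorphism $\Omega\to Y$, and its dilatation at $c$ is at most that of $h_c$ near $\chi(c)$; see \cite[\S2]{L2} and \cite[Lemma 2.1]{ALS}.

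Let $Z$ be well inside $\Omega$. Let $x(c)$ and $y(c)$ be two trajectories of the motion, meeting $\varphi$ at $c_x,c_y\in Z$. With a base point in $Z$, both $\chi|Z$ and the maps $h_c$, $c\in Z$, are uniformly quasisymmetric. Hence, for $c\in Z$ and $\xi\le C$,
\begin{equation}\label{e.tr}
|\varphi(c)-x(c)|\le\xi\,|y(c)-x(c)|\quad\Longrightarrow\quad|c-c_x|\le C\xi^a|c_y-c_x| .
\end{equation}

For a tile $\Delta$, let $\tilde L\subset f(U)$ be the domain of the univalent extension onto $\check U$ of the landing branch $f(V)\to U$. Put $\tilde\Delta=\Delta(\tilde L)$. By (P1), the pieces $U$, $f(U)$, $\check U$ and $\tilde L$ move over $\tilde\Delta$, hence so does $f(V)$. Also $g_c(0)$ extends to a diagonal for $\check U$ over $\tilde\Delta$.

\begin{lemma}[Collars]\label{l.col}
There is an admissible motion over $\tilde\Delta$ which fixes $0$ and extends the motion of $\partial U$. The tile $\Delta$ is well inside $\tilde\Delta$, and $\Delta^{\rm cen}$ is well inside $\Delta$. If $\Delta$ is a noncentral child and $V_j$ is a noncentral return domain of $U$, then $D_j=\{c\in\Delta:g_c(0)\in V_{j,c}\}$ is well inside $\Delta$.
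\end{lemma}

\begin{proof}
If $l\ge1$, let $\check\Delta$ be the parent tile and $\check V\supset U$ its central domain. Take a motion over $\check\Delta$ which extends those of $\partial\check U$ and $\partial\check V$. If $l=0$, let $\check\Delta$ be the truncated $1/2$-wake, over which $V^{-1}$ moves. The truncated Misiurewicz wake is relatively compact in $\check\Delta$, and $V^0\Subset V^{-1}$ over its closure \cite[\S3]{ALS}. So we can fix a motion and a disc $\check V\Subset V^{-1}$ whose images contain $V^0_c$ throughout this wake. In both cases $\tilde\Delta\Subset\check\Delta$, the tile $\Delta$ is well inside $\check\Delta$, and $\md(\check U_c\setminus\check V_c)\ge1/C$ on $\Delta$. To get the first claim, keep this motion outside $\check V$, add $\partial U$ and $0$, and extend over $\tilde\Delta$.

Base the motions at the centre $c_0$ of $\Delta$. Let $\Delta$ lie in the hyperbolic ball of radius $C$ about $c_0$ in $\check\Delta$, and consider the curves crossing $\tilde\Delta\setminus\overline\Delta$. Those which leave the ball of radius $2C$ have bounded extremal width. The holonomy of the motion over $\check\Delta$ maps the others, with bounded dilatation, to curves crossing $\check U\setminus\check V$. So they have bounded width too. Thus $\md(\tilde\Delta\setminus\overline\Delta)\ge1/C$.

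It follows that the motion of the first claim has bounded dilatation over $\Delta$, and so does its holonomy $\Delta\to U$. For $c\in\Delta$ we have $\md(U_c\setminus V_c)\ge\frac12\md(\check U_c\setminus U_c)\ge1/C$. So the sets $h_c^{-1}(V_c)\ni0$ lie in a hyperbolic ball of bounded radius in $U$. Hence $\Delta^{\rm cen}$ is well inside $\Delta$.

Now let $\Delta$ be a noncentral child, so that $U=\check V$. The double cover $\check g:U\to\check U$ maps $V$ and $V_j$ onto landing domains $L_0$ and $L_j$ of $U$. These move over $\check\Delta$, and
$$\md(U\setminus V_j)\ge\tfrac12\md(\check U\setminus L_j)\ge\tfrac12\md(\check U\setminus U)\ge1/C .$$
Extend the motion of $\partial\check U\cup\partial L_0\cup\partial L_j$ over $\check\Delta$. Over $\Delta$, lift it by $\check g$ to $\overline U\setminus V$, and extend again. The result is admissible. Its holonomy $\Delta\to U$ has bounded dilatation outside $\overline{\Delta^{\rm cen}}$, because $\Delta$ is well inside $\check\Delta$. It has bounded dilatation near $\overline{\Delta^{\rm cen}}$, because that set contains $c_0$ and is well inside $\Delta$. It maps $D_j$ onto $V_j$, and the last claim follows.
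\end{proof}

\begin{lemma}[One level]\label{l.one}
Let $J$ be a tile, $\lambda=\lambda(J)$ and $\Pi=\Pi(J)$.
\begin{itemize}
\item[(i)] $q/\check q\ge\lambda^C$ on $J$, and $q_{n+1}/q\ge\lambda^C$ on $\Pi$.
\item[(ii)] $|\Pi|\le C\lambda^a|J|$, and $\sup_{J'}d_J\le Cd(J')$ for each central child $J'$.
\item[(iii)] $\lambda(J')\le C\lambda^{1/2}$ for each noncentral child $J'$.
\item[(iv)] Suppose that $J$ is itself a noncentral child. Then each noncentral child $J'$ of rank $k$ has $\lambda(J')\le C\theta^k$, and lies in an interval $\tilde J'\subset J$ with $|J'|\le C\lambda^a|\tilde J'|$. For fixed $k$ these intervals are disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=(u,v)\ni c$ be as in Lemma~\ref{l.real}, and put $\omega=(v-u)/(f(q)-u)$. Then
\begin{equation}\label{e.om}
\Big(\frac{q_{n+1}}q\Big)^2=\frac{v-c}{f(q)-c}\le\omega\le C\frac q{\check q}.
\end{equation}
Applied to a noncentral child, this gives (iii). On $\Pi$ we have $|g(0)|\le\theta q$, so bounded distortion gives $v-c\ge(v-u)/C$. Thus the first inequality in \eqref{e.om} can be reversed on $\Pi$, up to a constant. The triples $(u,v,f(q))$ and $(0,q,\check q)$ move holomorphically over $\tilde\Delta$. By Lemma~\ref{l.col}, $\omega(c')\le C\omega(c)^a$ for all $c,c'\in J$, and likewise for $q/\check q$. This gives (i).

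For (ii), apply \eqref{e.tr} over $\tilde\Delta$, with $Z=\overline\Delta$, $x=0$ and $y=q$. Here $c_y$ is an endpoint of $J$. If $J'$ is a central child, then the orbit of $0$ under $g|V$ escapes for all parameters in $\tilde\Delta'$. So $\tilde\Delta'$ omits $W(J)$, and Lemma~\ref{l.col} gives $|J'|\le C\dist(J',W(J))$.

For (iv), let $V_w\subset V_j$ be the piece containing $g(0)$, for $c\in J'$, which $g^k$ maps univalently onto $U$. It moves over $\Delta$. Let $\tilde J'=\{c\in J:g_c(0)\in V_{w,c}\}$. These intervals are disjoint for fixed $k$. Let $x$, $y$ and $L_w$ be the preimages in $V_w$ of $0$, $q$ and $I^{n+1}$. For $c\in J'$ we have $g(0)\in L_w$, so $|g(0)-x|\le C\lambda|y-x|$ by \eqref{e.hyp}. Modify the last motion of the previous proof inside $V_j$, so that $x$ and $y$ are trajectories. Then \eqref{e.tr} with $Z=\overline{D_j}$ gives $|J'|\le C\lambda^a|\tilde J'|$.

Since $q_n\le\theta q_{n-1}$ here, the return domains of $I$ have bounded hyperbolic length by \eqref{e.ret}. So the noncentral branches expand the hyperbolic metric of $I$ uniformly, and $\ell_I(L_w)\le C\theta^k$. The interval $g(I^{n+1})$ joins $g(0)$ to $\partial I$, and $g(I^{n+2})\subset L_w$. By bounded distortion, $(q_{n+2}/q_{n+1})^2\le C\theta^k$.
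\end{proof}

\subsection{Central cascades}
Conjugating by $x\mapsto-x$ if necessary, we assume that the central branch of $g$ has a minimum at $0$.

\begin{lemma}[Near the ends of a window]\label{l.gap}
Let $J$ be a tile, $\lambda=\lambda(J)$, and let $c_r$ be the root of $W(J)$.
\begin{itemize}
\item[(i)] If $c$ lies in a central child, then $g(x)-x\ge(\lambda d_J(c))^Cq$ on $[q_{n+N},q_{n+1}]$.
\item[(ii)] If $c\in W(J)$, then $|R^1|\ge\lambda^Cq$, and each fixed point $z$ of $g|V$ satisfies $|1-Dg(z)|\ge\lambda^C|c-c_r|$.
\end{itemize}
\end{lemma}

\begin{proof}
For $c\in\Pi(J)$, bounded distortion gives $|Dg(x)|\asymp|x|q/q_{n+1}^2$ on $I^{n+1}$. By Lemma~\ref{l.one}(i), we have $|Dg|\le\lambda^{-C}$ there, and a real fixed point with multiplier at least $1$ has modulus at least $\lambda^Cq$. This bounds $|R^1|$.

Let $z_1,z_2$ be the fixed points of $g:V\to U$, and let $v=g(0)$. The functions
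$$u_1=(z_1-z_2)^2/q^2,\qquad u_2=(v+z_1)(v+z_2)/q^2$$
are holomorphic on $\Delta$. Let $\mathcal B\supset\Delta^{\rm cen}$ be a hyperbolic ball of bounded radius about the centre, and let $\mathcal B'$ be the ball of twice that radius. On $\mathcal B'$ we have $\md(U\setminus V)\ge1/C$, so
\begin{equation}\label{e.diam}
\diam V\le C\dist(V,\partial U)\le C|q| .
\end{equation}
The function $v/q$ omits $\pm1$ on $\Delta$ and vanishes at the centre, so it is bounded on $\mathcal B'$ by Schottky's theorem. Hence $|u_1|,|u_2|\le C$ on $\mathcal B'$.

Since $-z_i\in V$ and $v$ is a diagonal for $U$, the argument principle shows that $u_2$ has exactly two zeros. They are the centre and the tip. For $|t|<1$, the function $(t-Dg(z_1))(t-Dg(z_2))$ has exactly one zero, and it is simple, because the multiplier uniformises the main component of the connectedness locus. By Hurwitz's theorem there is at most one zero for $t=1$. So $u_1$ has a simple zero at $c_r$ and no other zero.

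By the first paragraph, $|u_1|\ge\lambda^C$ at the centre. Also $|u_2|\ge\lambda^C$ at the root, where $v$ and $z_1=z_2$ are positive. Divide $u_i$ by the Blaschke factors of its zeros in $\mathcal B'$, and call the quotient $\tilde u_i$. Harnack's inequality for $\log(C/|\tilde u_i|)$ gives $|\tilde u_i|\ge\lambda^C$ on $\mathcal B$. By Koebe's theorem, the factor vanishing at $c'\in J$ has modulus at least $|c-c'|/(C|J|)$ at $c\in\Pi(J)$. Therefore, on $\Pi(J)$,
\begin{equation}\label{e.u}
|u_1(c)|\ge\lambda^C|c-c_r|/|J|,\qquad|u_2(c)|\ge\lambda^C\big(\dist(c,W(J))/|J|\big)^2 .
\end{equation}

By \eqref{e.diam} and the maximum principle applied to $(z-z_1)(z-z_2)/(g(z)-z)$,
\begin{equation}\label{e.fac}
|g(z)-z|\ge\frac{|z-z_1||z-z_2|}{Cq}\qquad(z\in\overline V).
\end{equation}
Letting $z\to z_i$ gives $|1-Dg(z_i)|\ge|u_1|^{1/2}/C$, which completes (ii).

If the $z_i$ are not real, (i) follows from \eqref{e.fac} and the bound on $u_1$. Suppose that they are real, with $z_1\le z_2$. Since $c\notin W(J)$, we have $v<-z_2<0$ and $z_2<q_{n+N}\le|v|<q_{n+N-1}$. For $x\ge q_{n+N}$ we get
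$$x-z_1\ge x-z_2\ge\lambda^C(q_{n+N-1}-z_2)\ge\lambda^C|v+z_2|\ge\lambda^Cq|u_2|/2 .$$
Now (i) follows from \eqref{e.fac} and \eqref{e.u}.
\end{proof}

\subsection{Summing over the tree}

\begin{proof}[Proof of Proposition~\ref{p.mom}]
Fix $\nu=\nu_W$. By \eqref{e.nu}, $\int_Jd_J^{-2\tau}d\nu\le C\nu(J)$ for small $\tau$. Lemma~\ref{l.one}, \eqref{e.nu} and the Cauchy--Schwarz inequality then give an absolute $t>0$ such that, for all small $\tau\le t$,
\begin{equation}\label{e.t}
\int_{\Pi(J)}d_J^{-\tau}d\nu\le C\lambda(J)^{6t}\nu(J),\qquad\nu(J')\le C\lambda(J)^{6t}\nu(\tilde J').
\end{equation}
The second bound refers to case (iv) of that lemma. Define
$$M(J)=\nu(J)\,Q(J)^\tau\times\begin{cases}\lambda(J)^{5t}&\text{if $J$ is a noncentral child,}\\ \lambda(J)^{t}&\text{otherwise.}\end{cases}$$
We claim that, with $\lambda=\lambda(J)$,
\begin{equation}\label{e.mart}
\sum_{J'\text{ child of }J}M(J')\le C\lambda^tM(J).
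\end{equation}

A central child has $M(J')\le Q(J)^\tau\nu(J')d(J')^{-\tau}$. By Lemma~\ref{l.one}(ii) and \eqref{e.t}, these terms add up to at most $CQ(J)^\tau\lambda^{6t}\nu(J)$.

A noncentral child has $M(J')\le Q(J)^\tau\nu(J')\lambda(J')^{4t}$. If $J$ is a noncentral child, sum by rank, using Lemma~\ref{l.one}(iv). The total is at most $CQ(J)^\tau\lambda^{6t}\nu(J)\sum_k\theta^{4tk}$. If $J$ is not, Lemma~\ref{l.one}(iii) bounds the total by $CQ(J)^\tau\lambda^{2t}\nu(J)$. This suffices because $M(J)$ then carries the smaller exponent. So \eqref{e.mart} holds.

The sum of $M(J)$ over level $0$ is at most $1$. By \eqref{e.mart} and \eqref{e.lam}, the sum over all tiles is at most $\sum_l\prod_{k\le l}(C\theta^{tk})\le C$. With \eqref{e.t} we obtain
$$\sum_JQ(J)^\tau\int_{\Pi(J)}d_J^{-\tau}\,d\nu\le C .$$
This proves the third claim, since $d_J\le1$. By the Borel--Cantelli lemma, and since Misiurewicz parameters have measure zero, $Q$ is finite $\nu$-almost everywhere. Using \eqref{e.nu} once more near $c_*$, we get $\int Q^\tau d\nu\le C$.

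We have $\nu([-2,-3/4])\le\theta$. By H\"older's inequality, we may therefore decrease $\tau$ so that $\int_{[-2,-3/4]}Q^\tau d\nu\le\theta'<1$, uniformly in $W$. The windows $W'\subset W$ of the next order then satisfy
$$\sum_{W'}|W'|\,\QQ(W')^\tau\le\theta'|W|\,\QQ(W)^\tau .$$
This proves the second claim, and shows that infinitely renormalisable parameters have measure zero. The points of $W$ which lie in no $W'$ contribute at most $C|W|\QQ(W)^\tau$ to $\int\QQ^\tau dc$. The first claim follows.
\end{proof}

\section{From complexity to geometry --- Proof of Proposition \ref{p.geo}}\label{s.geo}

Let $c$ be exactly $j$ times renormalisable, with $\sigma^jc\le0$ and $\QQ=\QQ(c)<\infty$. Its {\it chain} is the following decreasing sequence of nice intervals. For $i=0,\dots,j$, list $R^i$. If $\sigma^ic<-3/4$, follow it by the transported $I^{-1}$. If $\sigma^ic<c_*$, follow that by the transported $I^{n_l}$, for all levels $l$ of $\sigma^ic$. In the doubling case $I^{-1}=R^{i+1}$ is listed once.

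By Lemmas~\ref{l.one}(i) and~\ref{l.gap}(ii), $|R^{i+1}|/|R^i|\ge Q(\sigma^ic)^{-C}$. Hence
\begin{equation}\label{e.R}
|R^j|\ge\QQ^{-C}.
\end{equation}
For nice intervals $I'\subset I$, put
$$\Gamma(I,I')=\inf\big\{|Df^k(f(x))|:x\in I,\ k\ge0,\ f(x),\dots,f^k(x)\notin I'\big\}.$$
The following estimate is proved in Appendix~\ref{s.app}.

\begin{lemma}[Key derivative estimate]\label{l.key}
Let $I'=B_{q'}\ne R^0$ belong to the chain or to the transported nest of $\sigma^jc$. Let $I$ be the smallest interval of the chain strictly containing $I'$. Then $\Gamma(I,I')\ge(q'/\QQ)^C$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p.geo}(a)]
Here $\sigma^jc$ is simple. We work with its transported nest.

If there is a last central level $l$, put $m_0=n_{l+1}-1$. By \eqref{e.R} and Lemma~\ref{l.one}(i), $q_{n_l}\ge\QQ^{-C}$. Lemma~\ref{l.gap}(i) then gives $q_{k-1}-q_k\ge\QQ^{-C}$ for $k=m_0$ and $k=m_0+1$. If no level is central, put $m_0=0$. For a quadratic map $f_{c'}$ with $c'<c_*$ we have $f_{c'}^2(0)+\alpha\ge(c_*-c')/C$, so the transported $I^0$ has $q_0\ge\QQ^{-C}$. In both cases, \eqref{e.lam} now gives
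\begin{equation}\label{e.m0}
q_{m_0}\ge\QQ^{-C},\qquad q_{k-1}-q_k\ge\QQ^{-C}q_k,\qquad\frac{q_{k+1}}{q_k}\le\theta_1^{k-m_0}\qquad(k\ge m_0)
\end{equation}
for an absolute $\theta_1<1$.

Let $m\ge m_0$ be minimal such that $q_{k+1}/q_k\le\epsilon_0$ for all $k\ge m$. Then $m-m_0\le C$. By \eqref{e.ret}, $(q_{k+1}/q_k)^2\le Cq_k/q_{k-1}$. If $m>m_0$, then $q_m/q_{m-1}>\epsilon_0$, and going backwards we get $q_m\ge q_{m_0}/C$. Put $I_k=I^{m+k}$. Then (T2) holds, and (T1) follows from \eqref{e.m0} and \eqref{e.ret}.

For (T3), let $k\ge m$ and $S=[q_k,q_{k-1}]$. Up to and including the first one which meets $I^k$, the iterates of $S$ have length at least $(q_k/\QQ)^C$, by Lemma~\ref{l.key} and \eqref{e.m0}. That iterate also contains a point outside $I^{k-1}$, because $I^{k-1}$ is nice. So it contains $S$ or $-S$, and the argument repeats. Hence $\varrho(q_{k-1})\ge(q_k/\QQ)^C$.

If $q_{k+1}\le r\le q_k$, then $f([0,r])$ has length $r^2$ and contains the point $f(q_{k+1})$, whose orbit avoids $I^k$. By Lemma~\ref{l.exp}, $\varrho(r)\ge\varrho(q_k)r^2/C$. In the same way $\varrho(q_k)\ge\varrho(q_{k-1})q_k^2/C$. This gives (T3) for $r\le q_m$, and hence for all $r\le1$.
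\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.geo}(b)]
The window of order zero is explicit, so let $W$ have order $j\ge1$. Let $c_0\in H$ be the superattracting parameter, $p$ its period, and $x_i=f_{c_0}^i(0)$.

By \eqref{e.R} and Lemma~\ref{l.key}, the disjoint intervals $f^i(R^j)$, $1\le i\le p$, have length at least $\QQ^{-C}$. So $p\le\QQ^C$. By bounded distortion, $\QQ^{-C}\le|Df^i(c_0)|\le\QQ^C$ for $i<p$. Also $|x_i|\ge\QQ^{-C}$ for $0<i<p$.

Take complex $z$ and $c$ with $|z|\le\epsilon$ and $|c-c_0|\le\epsilon^2$. The errors $e_i=f_c^i(z)-x_i$ satisfy
$$e_{i+1}=(2x_i+e_i)e_i+c-c_0 .$$
Hence $|e_i|\le\QQ^C\epsilon^2$ for $1\le i\le p$, provided that $|e_k|\le|x_k|/p$ for $1\le k<i$. For a suitable $\epsilon=\QQ^{-C}$ this proviso holds by induction, and $|f_c^p(z)|\le\epsilon/2$. So the complex hyperbolic component contains the disc of radius $\QQ^{-C}$ about $c_0$. This bounds $|H|$.

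The multiplier $\rho$ uniformises that component, and periodic points are bounded by $2$. By the estimates of Koebe and Cauchy, $|x'(c)|\le\QQ^C(1-|\rho|)^{-2}$. It remains to bound $1-|\rho|$ from below. Straightening preserves $\rho$. Write $\zeta=\dist(c,\partial H)$.

If $\rho\le0$, then (R1) gives $1+\rho\asymp\sigma^jc+3/4\ge\zeta^C/C$. If $\rho>0$, put $c'=\sigma^{j-1}c$. By (R1), $c'$ is at distance at least $\zeta^C/C$ from the root of its window of order one. In the doubling window $\rho=4(c'+1)$. In a window $W(J)$, apply Lemma~\ref{l.gap}(ii). In both cases $1-\rho\ge(\zeta/\QQ)^C$.
\end{proof}

\section{Densities of tame maps --- Proof of Proposition \ref{p.dens}}\label{s.dens}

Let $f$ be $K$-tame. Write $m_n(E)=|f^{-n}(E)\cap X|$, and let $\LL$ be the transfer operator of $f$ with respect to Lebesgue measure. By (T1) and \eqref{e.ret}, each return domain $T$ of $I_k$ satisfies
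\begin{equation}\label{e.len}
\ell_{I_0}(T)\le2\log(1+K)\quad(k=0),\qquad\ell_{I_k}(T)\le C(b_k/b_{k-1})^{1/2}\quad(k\ge1).
\end{equation}

\subsection{Mass near the critical point}

\begin{lemma}\label{l.mass}
If $\epsilon_0$ is a small enough absolute constant, then $m_n(B_r)\le K^Cr^{1/8}$ for all $n$ and $r$.
\end{lemma}

\begin{proof}
Call a pullback $Y\ni0$ of $I_k$ by $f^s$, $s\ge1$, {\it unimodal} if $f^{s-1}$ maps a neighbourhood of $f(Y)$ diffeomorphically onto $I_k$. List these pullbacks as $I_{k+1}=Y_0\supset Y_1\supset\cdots$, with times $s_0<s_1<\cdots$. The interval $f^{s_i}(Y_{i+1})$ lies in a return domain $T$ of $I_k$. So $(|Y_{i+1}|/|Y_i|)^2\le1-e^{-\ell}$ with $\ell=\ell_{I_k}(T)$. By \eqref{e.len},
$$|Y_i|\le\vartheta_k^i|I_{k+1}|,\qquad\vartheta_0=1-1/(CK^2),\qquad\vartheta_k=1/2\quad(k\ge1).$$

Let $E\subset I_k$ be an interval with $\ell=\ell_{I_k}(E)\le1$. Pull $I_k$ back along an orbit of length $j$ which ends in $E$. Either the pullback is diffeomorphic, or the first interval containing $0$ that we meet is some $Y_i$. By \eqref{e.hyp},
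\begin{equation}\label{e.basic}
m_j(E)\le\ell\,m_j(I_k)+\sum_{i:\,s_i\le j}m_{j-s_i}(E_i),\qquad E_i=Y_i\cap f^{-s_i}(E).
\end{equation}
The set $E_i$ has at most two components. By \eqref{e.sqrt}, each has hyperbolic length at most $C\sqrt\ell$ in $Y_i$, hence also in $I_{k+1}$.

Fix $n$, and let $M=\sup\{m_j(B_r)r^{-1/8}:j\le n,\ r>0\}$. This is finite because $0$ is not periodic. Let $\epsilon_1$ be small. For $r\le\epsilon_1b_0$, choose $k$ with $\epsilon_1b_{k+1}<r\le\epsilon_1b_k$, and apply \eqref{e.basic} to $E=B_r$. The first term is at most $C\epsilon_1^{7/8}Mr^{1/8}$.

The $i$th term of the sum is at most $M(\vartheta_k^ib_{k+1})^{1/8}$. For a second bound, apply \eqref{e.basic} again to the components of $E_i$ in $I_{k+1}$, and bound each new term by the mass of the whole unimodal pullback. This shows that the $i$th term is also at most $CM\xi b_{k+1}^{1/8}$, where
$$\xi=(r/b_k)^{1/2}+(b_{k+2}/b_{k+1})^{1/8}\le(r/b_k)^{1/2}+C(b_{k+1}/b_k)^{1/16}.$$
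Take the geometric mean of the two bounds and sum over $i$. We get
$$m_j(B_r)\le C\Big(\epsilon_1^{7/8}+\frac{\xi^{1/2}\epsilon_1^{-1/8}}{1-\vartheta_k}\Big)Mr^{1/8}.$$
For $k\ge1$ we have $\xi^{1/2}\le\epsilon_1^{1/4}+C\epsilon_0^{1/32}$. Choosing first $\epsilon_1$ and then $\epsilon_0$, we make the coefficient of $Mr^{1/8}$ at most $1/2$. For $k=0$ we have $b_1<r/\epsilon_1$, so $\xi\le C(Kr)^{1/16}$, and the same holds if $r\le K^{-C}$. For larger $r$ use $m_j(B_r)\le4$. Thus $M\le\max(M/2,K^C)$.
\end{proof}

\subsection{Growth of intervals and regularity of the density}

\begin{lemma}\label{l.grow}
There is an absolute $\gamma>0$ such that, for all $n\ge1$ and $h>0$,
$$|\{x\in X:r_n(x)<h\}|\le K^Ch^{2\gamma},\qquad[\LL^n1_X]_\gamma\le K^C .$$
\end{lemma}

\begin{proof}
We first show that, for $r<1/K$, the intervals $T_j=f^j([0,r])$ satisfy
\begin{equation}\label{e.big}
|T_j|\ge K^{-C}\qquad\text{for all }j\ge K^Cr^{-1/32}.
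\end{equation}
Choose $k$ with $b_{k+1}\le r<b_k$, and put $\Theta=C\log(2/r)$. By (T2), $k\le C\sqrt\Theta$. By (T3), $|T_j|\ge e^{-\Theta}$ for all $j$. Let $\TT_i=\{j\ge0:T_j\subset I_i\}$. Since the orbit of $f(b_{k+1})$ avoids $I_k$, we have $\TT_k=\{0\}$.

If $j<j'$ are consecutive in $\TT_i$, then $T_j$ lies in a return domain of $I_i$ with return time $j'-j$. If $j\notin\TT_{i+1}$, this domain is noncentral. By \eqref{e.len}, the return then multiplies hyperbolic length in $I_i$ by at least $2$ if $i\ge1$, and by at least $1+1/(CK)$ if $i=0$. This bounds the length of each run of such $j$. Hence $\#\TT_i\le C\Theta\,\#\TT_{i+1}$ for $1\le i<k$, with an extra factor $K$ for $i=0$.

Between consecutive times in $\TT_0$ the intervals avoid $I_0$. By Lemma~\ref{l.exp}, these times differ by at most $K^C\Theta$. Therefore
$$j_0=\max\TT_0\le K^C(C\Theta)^{k+1}\le K^Cr^{-1/32}.$$
The interval $T_{j_0+1}$ lies in no landing domain of $I_0$, so it contains a point whose orbit avoids $I_0$. Lemma~\ref{l.exp} now gives \eqref{e.big}.

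We may assume $h\le K^{-C}$. Let $u_j$ be the supremum of those $r$ with $|f^j([0,r])|<h$. By (T3) and \eqref{e.big}, $u_j\le\min(Kh^{1/C_1},K^Cj^{-32})$. By \eqref{e.lap} and Lemma~\ref{l.mass},
$$|\{r_n<h\}|\le K^C\sum_{j\ge1}u_j^{1/8}\le K^Ch^{1/(16C_1)}\sum_{j\ge1}j^{-2}.$$
This proves the first claim.

The function $\LL^n1_X$ is the sum of the functions $w=1_{X\cap T}|D\psi|$ over the maximal inverse branches $\psi:T\to\R$ of $f^n$. At points at distance at least $\sqrt h$ from $\partial T$, Koebe's theorem gives $|D\psi(y+h)/D\psi(y)-1|\le C\sqrt h$. It also shows that such points within $h$ of $\partial X$ carry at most a fraction $C\sqrt h$ of the mass of $w$. Summing over $\psi$,
$$\|\LL^n1_X(\cdot+h)-\LL^n1_X\|_{L^1}\le C\sqrt h+2|\{r_n<2\sqrt h\}|\le K^Ch^\gamma .\qedhere$$
\end{proof}

\subsection{Quantitative uniqueness}

\begin{lemma}\label{l.uniq}
Let $L\ge K$. Let $w_1,w_2$ be probability densities on $X$ with $w_1w_2=0$ and $[w_i]_\gamma\le L$. Then $\max_i\|\LL w_i-w_i\|_{L^1}\ge L^{-C}$.
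\end{lemma}

\begin{proof}
We find an interval $T_*$ of length at least $L^{-C}$, depending only on $f$ and $L$, with the following property. For each probability density $w$ on $X$ with $[w]_\gamma\le L$, there is $n\le L^C$ such that $\LL^nw\ge L^{-C}$ on three quarters of $T_*$. This suffices. Indeed, one of the $w_i$ vanishes on half of $T_*$, and then
$$L^{-C}\le\|\LL^nw_i-w_i\|_{L^1}\le n\|\LL w_i-w_i\|_{L^1}.$$

{\it Step 1: choice of a point.} The set $Y=\{w\ge1/8\}$ carries at least half the mass of $w$. The moving average of $w$ at scale $(4L)^{-1/\gamma}$ is bounded by $L^C$ and is within $1/4$ of $w$ in $L^1$. Hence $|Y|\ge y:=L^{-C}$.

By Lemma~\ref{l.grow}, there is $\rho_1=L^{-C}$ with $|\{r_j<\rho_1\}|\le y/8$ for all $j$. Let $s\le\rho_1$, to be chosen at the end, and put
$$m_0=\lceil C\rho_1^{-2}\log(1/s)\rceil,\qquad\rho=(Lm_0)^{-C},\qquad t=Cs\rho .$$
Each of the following conditions on $x$ fails on a set of measure at most $y/4$:
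\begin{itemize}
\item $r_j(x)\ge\rho_1$ for at least half of the times $1\le j\le m_0$;
\item $r_j(x)\ge2\rho$ for all $1\le j\le m_0$;
\item $\frac1{2t}\int_{-t}^t|w(x+z)-w(x)|\,dz\le4Lt^\gamma/y$.
\end{itemize}
For the first and third this is Markov's inequality, and for the second it is Lemma~\ref{l.grow}. Fix $x\in Y$ satisfying all three.

{\it Step 2: growth to size $\rho$.} By the first condition and \eqref{e.neh},
$$\sum_{j\le m_0}|Df^j(x)|^2\ge(1+\rho_1^2/16)^{m_0/2}.$$
So there is a first $m\le m_0$ with $|Df^m(x)|\ge1/s$, and then $|Df^m(x)|\le4/s$. Let $T\subset X$ be an interval of length $\rho$ with endpoint $f^m(x)$. By the second condition, the inverse branch through $x$ has $|D\psi|\asymp s$ on $T$, and $\psi(T)\subset[x-t,x+t]$. By the third, $\LL^mw\ge s/C$ on $T$ outside a set of measure $L^Cs^\gamma$.

{\it Step 3: reaching a common interval.} By Lemma~\ref{l.mass}, there is $r=\rho^C$ such that no iterate of $T$ lies in $B_{2r}$. Let $k\ge0$ be the first time that $f^k(T)$ meets $B_r$. By Lemma~\ref{l.exp} and (T3), $k\le\rho^{-C}$, and $f^k$ is monotone on $T$ with $r_k\ge\rho^C$ there. So its distortion on $T$ is at most $\rho^{-C}$. The interval $f^k(T)$ contains $(r,2r)$ or $(-2r,-r)$.

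Put $T_*=f((r,2r))$. Then $\LL^{m+k+1}w\ge s\rho^C$ on $T_*$, outside a set of relative measure $\rho^{-C}s^\gamma$. Since $1/\rho\le(L\log(1/s))^C$, this relative measure is below $1/4$ for a suitable $s=L^{-C}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.dens}]
By Lemma~\ref{l.grow} and the Kolmogorov--Riesz theorem, the Ces\`aro averages of $\LL^n1_X/|X|$ have a limit point in $L^1$. It is an invariant density. So $f_c$ is stochastic, and $[\phi_c]_\gamma\le K^C$.

Let $c<c'$, so that $X_{c'}\subset X_c$, and let $\LL$ be the transfer operator of $f_c$. Since $f_c=f_{c'}+c-c'$, the function $\LL\phi_{c'}$ is the translate of $\phi_{c'}$ by $c-c'$. So $u=\phi_c-\phi_{c'}$ satisfies
$$\|\LL u-u\|_{L^1}\le K^C|c-c'|^\gamma .$$
Its positive and negative parts satisfy $\LL u^\pm\ge(\LL u)^\pm$, and $\LL$ preserves integrals. Hence $\|\LL u^\pm-u^\pm\|_{L^1}\le2\|\LL u-u\|_{L^1}$.

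Suppose that $\omega=\|u\|_{L^1}/2$ is positive. Apply Lemma~\ref{l.uniq} to the densities $u^\pm/\omega$, with $L=K^C/\omega$. We get $(\omega/K)^C\le K^C|c-c'|^\gamma$, and the proposition follows.
\end{proof}

\appendix
\section{Proof of the key estimate Lemma \ref{l.key}}\label{s.app}

Let $I=B_q\supset I'=B_{q'}$ be consecutive intervals of the chain, or the pair in the statement. Let $g$ be the first return map to $I$. Take $x$ and $k$ as in the definition of $\Gamma(I,I')$, with $x\ne0$ (the case $x=0$ is the same, with $|Dg(x)|/|x|$ read as a limit). Let $x_1,\dots,x_i\in I\setminus I'$ be the returns of $x$ to $I$ up to time $k$. If $i=0$, then $|Df^k(f(x))|\ge\Gamma(I,I)$. Otherwise, by the chain rule,
\begin{equation}\label{e.chain}
|Df^k(f(x))|\ge\Gamma(I,I)\cdot\frac{|Dg(x)|}{|x|}\,|x_i|\cdot|Dg^{i-1}(x_1)| .
\end{equation}

If $I=I^{n}$ belongs to a level, let $\eta$ be as in Lemma~\ref{l.real}. If this level is central with $N<\infty$, let $\delta$ be the minimum of $(g(x)-x)/q$ on $[q_{n+N},q_{n+1}]$. Where $\eta$ or $\delta$ has not been defined, set it equal to $1$. We shall prove
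\begin{equation}\label{e.step}
\Gamma(I,I')\ge(\eta\,\delta\,q'/q)^C\,\Gamma(I,I).
\end{equation}
Constant factors can be absorbed here, since $q'/q\le\theta$.

This implies the lemma. Indeed, $\Gamma(I',I')\ge\Gamma(I,I')$ and $\Gamma(R^0,R^0)=1$, so we can multiply \eqref{e.step} along the chain, and the ratios $q'/q$ telescope. Each $\eta$ is at least $1/C$ or at least the preceding $\delta$. The product of all the $\delta$ is at least $\QQ^{-C}$, by Lemma~\ref{l.gap}(i), the quasisymmetry of the conjugacies, and the definition of $\QQ$.

\smallskip
{\it Case 1: $I$ is restrictive and $I'=I^{-1}$.} Here $g=F$, and (R2) gives $|DF(x)|\ge|x|/(Cq)$. Both fixed points of $F$ repel. By the minimum principle, $|DF|\ge1$ on $I\setminus I'$. So \eqref{e.step} follows from \eqref{e.chain}.

\smallskip
{\it Case 2: $I=I^n$ belongs to a level.} By \eqref{e.Dg},
\begin{equation}\label{e.two}
|Dg(x)|\ge\frac{\eta|x|}{Cq}\ \text{ everywhere},\qquad|Dg|\ge1\ \text{ on }\ \mathcal N=\{q-|x|\le\eta q/C\}.
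\end{equation}
We may assume that $\mathcal N$ is disjoint from $I^{n+1}$. It remains to bound $|Dg^{i-1}(x_1)|$ from below. Let $t\le i$ be the last index with $x_t\notin\mathcal N$. If there is none, we are done. Let $m\le t$ be minimal such that $x_m,\dots,x_{t-1}\in I^{n+1}$, so that $x_m\notin\mathcal N$. We split the orbit at $m$ and at $t$.

The last part has $|Dg^{i-t}(x_t)|\ge\eta q'/(Cq)$, by \eqref{e.two}.

If $m>1$, then $x_{m-1}$ lies in a noncentral domain. As in the proof of Lemma~\ref{l.real}, $g^{m-1}$ maps a subinterval of $I$ around $x_1$ diffeomorphically onto $I$. It does not contract the hyperbolic metric of $I$. Hence the first part has $|Dg^{m-1}(x_1)|\ge(q^2-x_m^2)/q^2\ge\eta/C$.

For the middle part, let $y_0<y_1<\cdots$ be the numbers $|x_m|,\dots,|x_{t-1}|$. They form an orbit of the central branch in $[q',q_{n+1})$. By the minimum principle, $G=\{y\in(0,q_{n+1}):Dg(y)\ge1\}$ is an interval, and $Dg$ increases to the left of it. Points of $G$ cause no loss.

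To the right of $G$, or everywhere if $G$ is empty, $g(y)-y\ge q-q_{n+1}\ge q/C$. So at most $C$ of the points lie there, and each contributes a factor at least $\eta q'/(Cq)$.

If $I'$ is restrictive, then $Dg(q')\ge1$, and no point lies to the left of $G$. Otherwise, let $y_0,\dots,y_h$ be the points to the left of $G$. By convexity, $g(y_j)-y_j\le Dg(y_j)(y_j-y_{j-1})$ for $1\le j\le h$. Therefore
$$\prod_{j=0}^hDg(y_j)\ge Dg(y_0)\,\frac{g(y_h)-y_h}{g(y_0)-y_0}\ge\frac{\eta q'}{Cq}\,\delta .$$
This proves \eqref{e.step} in Case 2.

\smallskip
{\it Case 3: $I=I^{-1}$ and $I'=I^0$.} The first bound in \eqref{e.two} holds with $\eta=1$, by Case 1 and since $I^{-1}$ is comparable to the restrictive interval. Let $y\in(q',q)$ be the zero of $g=F^2$. Then $q-y\ge q/C$, by compactness of $[-2,c_*]$ and quasisymmetry. The map $g$ sends $(q',y)$ onto half of $I$, so $|Dg|\ge1$ somewhere in $(q',y)$. Also $|Dg(q)|\ge1$. By the minimum principle, $|Dg|\ge1$ on $[y,q]$. Thus \eqref{e.two} holds. Both branches on $I\setminus\overline{I'}$ are diffeomorphisms onto $I$, so the argument of Case 2 applies with no middle part.\qed

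\end{document}
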